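\documentclass[12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\dist}{\operatorname{dist}}
\def\D{{\mathbb D}}
\def\R{{\mathbb R}}
\def\H{{\mathbb H}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\cA{{\cal A}}
\def\cD{{\cal D}}
\def\cN{{\cal N}}
\def\eps{\varepsilon}
\def\1{{\bf 1}}
\def\SLE{\mathrm{SLE}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{A sharp Makarov theorem \\ for SLE and critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We identify the optimal constant in the Makarov theorem for $\SLE_\kappa$, for every $4<\kappa<8$, in terms of the universal integral means spectrum. We give a formula for the dimension of the SLE trace on the boundary of an arbitrary simply connected domain, and find its extreme values. We also determine the corresponding exponent for critical percolation in arbitrary lattice domains.
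\end{abstract}

\section{Introduction}

For $4<\kappa<8$, the stochastic Loewner evolution touches the boundary of the domain in which it grows. Let $\gamma$ be the chordal $\SLE_\kappa$ trace in the upper half plane $\H$ from $0$ to $\infty$ \cite{RS}, and set
$$Z=\gamma(0,\infty)\cap(\R\setminus\{0\}),\qquad p=\frac8\kappa-1\in(0,1).$$
Then $Z$ has Hausdorff dimension $1-p=2-8/\kappa$ \cite{AS,SZ}. The SLE in a simply connected domain $G\subsetneqq\C$ is the image of $\gamma$ under a conformal map $f$ from $\H$ onto $G$. Garban, Rohde and Schramm \cite{GRS} proved that this image is continuous away from its endpoints. It meets $\partial G$ in the set $f(Z)$, where $f(x)=\lim_{y\downarrow0}f(x+iy)$.

Call a deterministic Borel set $Y\subset\partial G$ a {\it carrier} if $f(Z)\subset Y$ almost surely. Makarov \cite{M1} proved that harmonic measure always lives on a set of dimension one. The analog in \cite{GRS} says that there is always a carrier whose dimension is bounded by a constant less than $2$, depending only on $\kappa$. That paper leaves the best constant open, and it asks for the dimension of $f(Z)$ itself. We address both questions.

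For $F$ univalent in the unit disc $\D$ and $t\ge0$, let
$$\beta_F(t)=\limsup_{r\to1}\frac{\log\int_{|z|=r}|F'|^t\,|dz|}{\log(1/(1-r))}.$$
The {\it universal integral means spectrum} $B(t)$ is the supremum of $\beta_F(t)$ over bounded univalent $F$. The function
$$\Pi(t)=B(t)+1-t$$
is convex and continuous, equals $1$ at $t=0$, and vanishes for $t\ge2$; see \cite{M3,P}. Define $D(\kappa)\in(0,2)$ and $d(\kappa)$ by
\begin{equation}\label{e.def}
\Pi\bigl(D(\kappa)\bigr)=p,\qquad
d(\kappa)=\inf\Bigl\{\frac{p\,t}{p-\Pi(t)}:\ t>0,\ \Pi(t)<p\Bigr\}.
\end{equation}

\begin{thm}\label{t.carrier}
Let $\kappa\in(4,8)$. Every simply connected domain $G\subsetneqq\C$ has a carrier of dimension at most $d(\kappa)$. For every $d<d(\kappa)$ there is a bounded simply connected domain in which every carrier has dimension greater than $d$.
\end{thm}

A carrier has to accommodate all samples of the curve, and a single sample is much smaller. In \cite{GRS} an upper bound for $\dim f(Z)$ is sketched for John domains. The next theorem makes no assumption on the domain.

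\begin{thm}\label{t.trace}
Let $\kappa\in(4,8)$ and let $f:\H\to G$ be a conformal homeomorphism.
\begin{enumerate}
\item[(i)] The essential supremum of $\dim f(Z)$ equals the supremum of those $d$ for which some probability measure $\mu$, carried by the points of $\R\setminus\{0\}$ where $f$ has a finite limit, satisfies
\begin{equation}\label{e.energy}
\iint\frac{d\mu(x)\,d\mu(y)}{|x-y|^{p}\,|f(x)-f(y)|^{d}}<\infty .
\end{equation}
\item[(ii)] Almost surely, $2-8/\kappa\le\dim f(Z)\le D(\kappa)$.
\item[(iii)] There is a bounded domain $G$ for which $\dim f(Z)=D(\kappa)$ almost surely.
\end{enumerate}
\end{thm}

The case $\kappa=6$ was interpreted in \cite{GRS} as a statement about the scaling limit of percolation. We prove a version on the lattice, for domains that may be rough all the way down to the mesh size. Tile the plane by regular hexagons of side $1$, and declare each one open with probability $1/2$, independently. Let $\cD_n$ be the family of simply connected domains $\Omega$ that are interiors of unions of hexagons and satisfy
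$$\{|z|<n\}\subset\Omega\subset\{|z|<2n\}.$$
A hexagon of $\Omega$ with an edge on $\partial\Omega$ is a {\it boundary hexagon}. It is {\it reached} if an open path in $\Omega$ joins it to $\{|z|<n/2\}$. Let $\cN(\Omega)$ be the number of reached boundary hexagons.

\begin{thm}\label{t.perc}
As $n\to\infty$,
$$\max_{\Omega\in\cD_n}\E\,\cN(\Omega)=n^{D(6)+o(1)}.$$
Moreover, for every $\eta>0$ there is $c>0$ with the following property. For large $n$, every $\Omega\in\cD_n$ has a deterministic set of at most $n^{d(6)+\eta}$ hexagons which contains all the reached boundary hexagons with probability at least $1-n^{-c}$.
\end{thm}

The function $B$ is not known explicitly, so these theorems identify the sharp constants without evaluating them. By (\ref{e.def}), evaluating $D(\kappa)$ for all $\kappa$ is the same problem as evaluating $B$ on $(0,2)$. Binder, Ivrii, Prause and Smirnov \cite[Theorem 1.1]{BIPS} recently proved that $B(t)<t^2/4$ for $0<t<2$, and Beliaev and Smirnov \cite{BS} showed that $B(1)>0.23$. With these inputs we obtain the following estimates.

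\begin{prop}\label{p.numbers}
For all $\kappa\in(4,8)$,
$$D(\kappa)<2-2\sqrt{8/\kappa-1},\qquad d(\kappa)<1+\sqrt{2-8/\kappa}.$$
We have $0.71<D(6)<0.846$, and $d(\kappa)-1$ is comparable to $\sqrt{\kappa-4}$ as $\kappa\downarrow4$. The inequality $\dim f(Z)<1$ holds almost surely in every domain if and only if $\kappa<8/(1+B(1))$. This threshold lies between $6.4$ and $6.51$.
\end{prop}

Thus a critical percolation cluster meets the boundary of every domain in $\cD_n$ in fewer than $n^{0.846}$ hexagons on average, although that boundary may contain of order $n^2$ hexagons. Some domains do exceed the exponent $2/3$ of a straight boundary.

Several of our tools have well known ancestors. The proof of Lemma \ref{l.cap} adapts the first-entrance arguments of \cite{BPP,FS}, and (\ref{e.energy}) is an analog of the thermal capacity formula of Khoshnevisan and Xiao \cite{KX} for Brownian motion. Section 3 is in the spirit of Makarov's multifractal theory \cite{M2,M3}, and its extremal domains are conformal snowflakes as in \cite{CJ,BS}. We prove the forms of these results that we need. The crossing estimates of Section 4 use ideas from \cite{KS,SS}. For random walk, a lattice version of Makarov's theorem is due to Lawler \cite{L}.

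In Section 6 we use the same method to decide when two independent SLE curves on opposite sides of a Jordan curve can meet.

\section{Capacity}

Let $g_t$ be the Loewner maps of $\gamma$ and $W_t$ the driving function. For $x>0$, let $T_x$ be the time at which $x$ is swallowed. This is the first time that $\gamma$ hits $[x,\infty)$. Write $I_\alpha(\mu)=\iint|x-y|^{-\alpha}\,d\mu\,d\mu$. By scaling and symmetry, it is enough to study $Z\cap[1,2]$.

We recall some facts from \cite[Section 2]{SZ}. The process
$$M^x_t=\Bigl(\frac{g_t'(x)}{g_t(x)-W_t}\Bigr)^p,\qquad t<T_x,$$
is a local martingale, and for fixed $x$ it tends to $0$ as $t\uparrow T_x$. For $0<\eps<1$, let $C_\eps$ be the set of $x\in[1,3]$ for which $M^x$ reaches $\eps^{-p}$. By the Koebe $1/4$-theorem, $C_\eps$ lies within distance $4\eps$ of $\gamma$. Let $\bar M^x$ be the process $M^x$ stopped on reaching $\eps^{-p}$, and continued by $0$ after $T_x$ if it does not reach that value. It is a bounded continuous martingale with terminal value $\eps^{-p}\1_{x\in C_\eps}$. With $k_\eps(x,y)=(|x-y|+\eps)^{-p}$, Propositions 2.3 and 2.4 of \cite{SZ} give
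\begin{equation}\label{e.SZ}
\P[x\in C_\eps]=(\eps/x)^p,\qquad \P[x,y\in C_\eps]\le C\,\eps^{2p}\,k_\eps(x,y).
\end{equation}

The first half of the next lemma is the second moment method, as used in \cite{GRS}. The second half is its converse. Random measures may be defined on an extension of the probability space.

\begin{lemma}\label{l.cap}
(a) Let $\mu$ be a finite measure on $[1,2]$ with $I_p(\mu)<\infty$. There is a random measure $\nu$ carried by $Z$ such that
$$\E\,\nu(dx)=x^{-p}\mu(dx),\qquad \E[\nu(dx)\,\nu(dy)]\le C\,|x-y|^{-p}\mu(dx)\,\mu(dy).$$
(b) Let $\nu$ be any random measure carried by $Z\cap[1,2]$, and let $\mu=\E\,\nu$. Then
$$I_p(\mu)\le C\,\E\bigl[\nu(\R)^2\bigr].$$
\end{lemma}

\begin{proof}
For (a), let $\nu_\eps=\eps^{-p}\1_{C_\eps}\mu$. By (\ref{e.SZ}), these measures satisfy the two stated relations, and their total masses are bounded in $L^2$. Take a subsequential limit in law of the pair formed by the closed set $\gamma[0,\infty)$ and $\nu_\eps$. The limiting measure is carried by $Z$. The first relation passes to the limit by uniform integrability, and the second by Fatou's lemma.

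For (b), we may assume that the right side is finite. We start with a pathwise inequality. Let $x\in Z\cap[1,2]$ and $y>x$. The curve meets $(0,\infty)$ in increasing order, so $T_x<T_y$. For $t<T_x$, the derivative
$$g_t'(u)=\exp\Bigl(-\int_0^t\frac{2\,ds}{(g_s(u)-W_s)^2}\Bigr)$$
increases with $u\ge x$. Hence $g_t(y)-g_t(x)\le(y-x)\,g_t'(y)$. As $t\uparrow T_x$ we have $g_t(x)-W_t\to0$, and therefore
\begin{equation}\label{e.path}
M^y_{T_x}\ge(y-x)^{-p}.
\end{equation}

Let $S_t=\int\bar M_t^{y+\eps}\,\mu(dy)$ and $J_\eps=\iint k_\eps\,d\mu\,d\mu<\infty$. Then $S$ is a bounded continuous martingale. By (\ref{e.SZ}) and Doob's inequality, $\E[\sup_tS_t^2]\le CJ_\eps$. If $x\in Z\cap[1,2]$ and $x\le y\le2$, then $\bar M^{y+\eps}_{T_x}\ge k_\eps(x,y)$. Indeed, either the martingale has been stopped at the value $\eps^{-p}$, or (\ref{e.path}) applies. Thus
$$\int_{y\ge x}k_\eps(x,y)\,\mu(dy)\le\sup_tS_t\qquad\text{for all }x\in Z\cap[1,2].$$
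Integrate against $\nu(dx)$ and take expectations. By symmetry and Cauchy--Schwarz,
$$\tfrac12J_\eps\le\E\bigl[\nu(\R)\sup_tS_t\bigr]\le C\,\E\bigl[\nu(\R)^2\bigr]^{1/2}J_\eps^{1/2}.$$
Divide by $J_\eps^{1/2}$ and let $\eps\to0$.
\end{proof}

Let $A\subset[1,2]$ be a Borel set. Apply (b) to a unit mass at a measurably chosen point of $Z\cap A$, with $\nu=0$ if there is no such point. Together with (a), this shows that $Z$ misses $A$ almost surely if and only if $A$ carries no probability measure of finite $p$-energy. It also gives, for intervals $I\subset[1,2]$,
\begin{equation}\label{e.hit}
\P[Z\cap I\ne\emptyset]\le C\,|I|^p.
\end{equation}

\begin{lemma}\label{l.meet}
Let $A\subset\R$ be a Borel set with $\dim A>p$ which is invariant under a dense group of translations. Then $\dim(Z\cap A)\ge\dim A-p$ almost surely.
\end{lemma}

\begin{proof}
Fix $s$ with $p<s<\dim A$. We claim that $A\cap[r,2r]$ carries a probability measure of $s$-energy at most $Cr^{-s}$, with $C$ independent of $r>0$. By Frostman's lemma and invariance, there is a probability measure $\mu$ on $A\cap(r,3r/2)$ with $I_s(\mu)<\infty$. Average $m$ translates of $\mu$ by independent uniform shifts in $(0,r/2)$. The expected energy of the average is at most $I_s(\mu)/m+Cr^{-s}$. Translation is continuous in the energy norm, so the shifts can be moved into the dense group. Taking $m$ large proves the claim.

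Rescale this measure to $[1,2]$ and apply Lemma \ref{l.cap}(a). The resulting measure $\nu$ has finite $(s-p)$-energy almost surely, and it is nonzero with probability at least some $c>0$ independent of $r$. Hence
$$\P\bigl[\dim(Z\cap A\cap[r,2r])\ge s-p\bigr]\ge c.$$
With probability at least $c$, this event occurs for infinitely many $r=2^{-j}$. Since $T_{2r}\to0$ as $r\to0$, Blumenthal's zero-one law shows that this probability is one.
\end{proof}

\section{Conformal distortion}

Let $f$ be univalent in $\H$. For a dyadic interval $I$ with center $x_I$, put
$$z_I=x_I+i|I|,\qquad d_I=|I|\,|f'(z_I)|.$$
Let $I_n(x)$ be the half-open dyadic interval of length $2^{-n}$ containing $x$. We use the Koebe theorems \cite{P} freely. They show that $d_I$ is comparable to the distance from $f(z_I)$ to $\partial f(\H)$. They also show that the image of the box $I\times[|I|/2,|I|)$ has diameter comparable to $d_I$ and area comparable to $d_I^2$.

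\begin{lemma}\label{l.cover}
Let $\theta>0$. Suppose that $E\subset[1,2)$ and that $d_{I_n(x)}\le2^{-\theta n}$ for all $x\in E$ and $n\ge n_0$. Let $N(r)$ be the number of dyadic intervals $I\subset[1,2)$ which meet $E$ and satisfy $d_I\ge r$. Then for small $r$, the set $f(E)$ is covered by $N(r)$ discs of radius $Cr\log(1/r)$.
\end{lemma}

\begin{proof}
For $x\in E$, let $n$ be the last index with $d_{I_n(x)}\ge r$. By the distortion theorem, $d_{I_n(x)}\le Cr$. The limit $f(x)$ exists, and
$$|f(x)-f(z_{I_n(x)})|\le C\sum_{m\ge n}d_{I_m(x)}\le Cn_0r+C\sum_{m\ge0}\min(r,2^{-\theta m})\le Cr\log(1/r).\qedhere$$
\end{proof}

In the opposite direction we have the following compression estimate; compare \cite{M2}.

\begin{lemma}\label{l.compress}
Let $\theta>0$. Suppose that at each $x\in A\subset\R$ the limit $f(x)$ exists and is finite, and that $y\,|f'(x+iy)|\ge y^{\theta+o(1)}$ as $y\downarrow0$. Then $\dim f(A)\ge(\dim A)/\theta$.
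\end{lemma}

\begin{proof}
Fix $\theta'>\theta$. By countable stability, we may assume that $A$ is bounded and that $y|f'(x+iy)|\ge y^{\theta'}$ for all $x\in A$ and $y\le y_0<1/4$. Let $\Delta$ be a disc of small radius $r$, and let $x\in A$ satisfy $f(x)\in\Delta$. The image of the segment from $x+iy_0$ to $x$ starts outside $2\Delta$. So it has a final piece in $2\Delta$ of length at least $r$. This piece meets the image of the box over some $I=I_n(x)$ with $d_I\ge cr/n^2$.

Since $\Delta$ meets $\partial f(\H)$, we have $d_I\le Cr$. Thus $|I|^{\theta'}\le Cr$, and the image of the box lies in $C\Delta$. Comparing areas, at most $Cn^4$ intervals of length $2^{-n}$ arise in this way. For $\alpha,\eps>0$, the set $A\cap f^{-1}(\Delta)$ is therefore covered by intervals with
$$\sum|I|^\alpha\le C\sum_{2^{-n\theta'}\le Cr}n^4\,2^{-n\alpha}\le C\,r^{\alpha/\theta'-\eps}.$$
Summing over a cover of $f(A)$ gives $\dim A\le\theta'\dim f(A)$.
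\end{proof}

We now construct extremal domains. For an integer $L\ge2$ and $0\le j<L$, put $\zeta_j=\exp(2\pi i(j+i)/L)$. Call $(s,\theta)\in[0,1]^2$ a {\it profile} if, along some sequence $L\to\infty$, there are univalent maps $F=F_L:\D\to\D$ with $F(0)=0$ such that
$$|F'(\zeta_j)|/L\ge L^{-\theta-o(1)}\quad\text{for at least $L^{s-o(1)}$ indices }j.$$
The profiles form a compact set, which contains $(1,1)$ because of the identity map. Let $\cA$ be its convex hull.

\begin{lemma}\label{l.snow}
For every $(s,\theta)\in\cA$ there are a univalent map $f:\H\to\H$, a compact set $A_0\subset[0,1]$ with $\dim A_0\ge s$, and a dense subgroup $\Gamma\subset\R$, with the following properties. We have $f(z+1)=f(z)+1$ and $|f(z)-z|\le2$. Moreover,
\begin{equation}\label{e.snow}
y\,|f'(x+iy)|\ge y^{\theta+o(1)}\qquad\text{as }y\downarrow0,
\end{equation}
uniformly for $x\in A_0$, and pointwise for $x\in A_0+\Gamma$.
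\end{lemma}

\begin{proof}
A {\it pattern of base $N\ge2$} is a univalent map $\varphi$ from $\{\Im z>-1/N\}$ into $\H$ such that $\varphi(z+1)=\varphi(z)+1$, and $|\varphi(z)-z|\le1$ on $\H$.

First suppose that $(s,\theta)$ is a profile, and let $F$ and $L$ be as in the definition. Put
$$\psi(z)=\frac1{2\pi i}\log F\bigl(e^{2\pi i(z+i/L)}\bigr).$$
The distortion theorem gives $|F'(0)|\ge L^{-5}$ for large $L$. It also gives
$$\Bigl|\log\frac{F(\zeta)}{\zeta F'(0)}\Bigr|\le C\log L\qquad\text{for }|\zeta|\le e^{-2\pi/L}.$$
So a suitable branch of $\psi$ satisfies $|\psi(z)-z|\le m$ on $\H$, where $m=\lceil C'\log L\rceil$. By the Schwarz lemma, $|\psi'(j/L)|\ge|F'(\zeta_j)|$. Hence $\varphi(z)=\psi(mz)/m$ is a pattern of base $N=mL=L^{1+o(1)}$. It has at least $N^{s-o(1)}$ digits $j\in\{0,\dots,N-1\}$ with $|\varphi'(j/N)|\ge N^{1-\theta-o(1)}$.

A general point of $\cA$ is a convex combination of finitely many profiles. Choose a pattern for each of them, and repeat these patterns for a long time, giving each its share of the sum of the logarithms of the bases. Then pass to more accurate patterns, and continue in this way. If each change is made late enough, we obtain patterns $\varphi_k$ of bases $N_k\to\infty$ and sets of digits $J_k$ such that, with $P_n=N_1\cdots N_n$,
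\begin{gather*}
\log N_{n+1}=o(\log P_n),\qquad\prod_{k\le n}\#J_k\ge P_n^{s-o(1)},\\
\prod_{k\le n}\,\min_{j\in J_k}|\varphi_k'(j/N_k)|\ge P_n^{1-\theta-o(1)}.
\end{gather*}
Let $A_0=\{\sum_kj_k/P_k:j_k\in J_k\}$ and $\Gamma=\bigcup_kP_k^{-1}\Z$. The uniform measure on the digits shows that $\dim A_0\ge s$.

Starting with the identity at stage $n+1$, define maps $f_n,\dots,f_1$ by
\begin{equation}\label{e.rec}
f_k(z)=\varphi_k\bigl(f_{k+1}(N_kz)/N_k\bigr).
\end{equation}
By induction they are univalent self-maps of $\H$, commute with integer translations, and move points by at most $2$. Let $n\to\infty$ along a diagonal subsequence. The limits $f_k$ have the same properties and satisfy (\ref{e.rec}) for all $k$. Set $f=f_1$.

Let $z=x+iy$, where $x$ has digits $j_k$ and $1/P_{n+1}<y\le1/P_n$. The chain rule gives
$$f'(z)=f'_{n+1}(P_nz)\prod_{k\le n}\varphi_k'(w_k),\qquad w_k=f_{k+1}(P_kz)/N_k.$$
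Modulo $1$, the point $w_k\in\H$ lies within $4/N_k$ of $j_k/N_k$. Hence $|\varphi_k'(w_k)|\ge c\,|\varphi_k'(j_k/N_k)|$ with an absolute constant $c$. By Cauchy's estimate, $|f'_{n+1}|$ is comparable to $1$ at height $10$, so the distortion theorem gives $|f'_{n+1}(P_nz)|\ge c/N_{n+1}$. Since $n=o(\log P_n)$, this proves (\ref{e.snow}) on $A_0$. Adding an element of $\Gamma$ changes only finitely many digits.
\end{proof}

\begin{lemma}\label{l.dual}
Let $t>0$.
\begin{enumerate}
\item[(a)] $\Pi(t)=\max\{s-\theta t:(s,\theta)\in\cA\}$.
\item[(b)] For $q>\Pi(t)$ there is $C$ such that, for every univalent $F:\D\to\D$ with $F(0)=0$ and every $j\ge0$,
$$\sum_\zeta\bigl((1-|\zeta|)\,|F'(\zeta)|\bigr)^t\le Ce^{qj}.$$
Here $\zeta$ runs over any set that is $1$-separated in the hyperbolic metric and whose points are at distance between $j$ and $j+1$ from $0$.
\item[(c)] Some $(s,\theta)\in\cA$ has $s>p$, $\theta>0$ and $(s-p)/\theta=D(\kappa)$.
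\item[(d)] For every $d<d(\kappa)$, some $(s,\theta)\in\cA$ has $s>p$, $\theta>0$ and $s/\theta>d$.
\end{enumerate}
\end{lemma}

The hyperbolic metric has curvature $-1$ throughout. Part (b) is the known uniform version of the definition of $B$ \cite{CJ,M3}.

\begin{proof}
Let
$$\Pi^*(t)=\limsup_{L\to\infty}\frac1{\log L}\log\sup_F\sum_j\bigl(|F'(\zeta_j)|/L\bigr)^t,$$
the supremum being over the maps in (b). Clearly $\Pi\le\Pi^*$. The numbers $|F'(\zeta_j)|/L$ are bounded. Those below $1/L$ contribute at most $L^{1-t}$, which corresponds to the profile $(1,1)$. The others fall into $O(\log L)$ dyadic classes. Keeping the class with the largest contribution gives $\Pi^*(t)\le\max_\cA(s-\theta t)$.

Conversely, let $f$ be given by Lemma \ref{l.snow}, and define
\begin{equation}\label{e.F}
F(e^{2\pi iz})=e^{2\pi if(z)}.
\end{equation}
This is a bounded univalent map of $\D$. The set $A_0$ meets at least $2^{n(s-o(1))}$ dyadic intervals of length $2^{-n}$. So (\ref{e.snow}) gives $\beta_F(t)+1-t\ge s-\theta t$. This proves (a) and the equality $\Pi=\Pi^*$, which implies (b) by the distortion theorem.

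Since $\Pi(2)=0$, we have $\theta\ge s/2$ on $\cA$. Part (c) now follows from (a) with $t=D(\kappa)$.

For (d), choose $d'>0$ with $d<d'<d(\kappa)$, and put $\theta_1=p/d'$. Suppose that $\cA$ misses the quadrant $\{s\ge p,\ \theta\le\theta_1\}$. Then a line strictly separates the two sets, and by compactness of $\cA$ we may take it to be neither horizontal nor vertical. So there is $t>0$ with $s-\theta t<p-\theta_1t$ on $\cA$. By (a), $\Pi(t)<p$ and $pt/(p-\Pi(t))<d'$, contradicting (\ref{e.def}). Thus $\cA$ contains a point with $s\ge p$ and $s/\theta\ge d'$. Move it slightly towards $(1,1)$.
\end{proof}

\section{Crossing estimates}

We use the Harris--FKG inequality, the RSW estimates, and Smirnov's theorem \cite{Sm}; see \cite{BR} for all three. The last of these says that crossing probabilities of a Jordan domain with four marked points converge to Cardy's conformally invariant formula. For a rectangle of length $a$ and width $b$, with $a/b$ bounded below, the limit for a lengthwise crossing is comparable to $\exp(-\pi a/(3b))$.

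Let $\Omega\in\cD_n$ and let $x$ be a boundary hexagon. Let $\ell=\ell(x)$ be the hyperbolic distance in $\Omega$ from $0$ to the center of $x$. Map the strip $\Sigma=\{|\Im\zeta|<\pi/2\}$ conformally onto $\Omega$ by $\psi$, so that $\psi(0)=0$ and $\psi(\ell)$ is that center. On the real axis, $\psi$ is a geodesic with unit speed. Put $\rho(u)=\dist(\psi(u),\partial\Omega)$. The Koebe theorems give
\begin{equation}\label{e.rho}
|\psi'(u)|\le2\rho(u),\qquad\rho(u')\ge c\,\rho(u)\,e^{-2|u-u'|}.
\end{equation}

\begin{lemma}\label{l.cross}
(a) There are absolute constants with $\P[x\text{ is reached}]\le Ce^{-c\ell}$.

(b) For every $\eps>0$ there is $K$, depending only on $\eps$, with the following property. If $J_1,\dots,J_k\subset[0,\ell]$ are intervals with disjoint interiors on which $\rho\ge K$, then
$$\P[x\text{ is reached}]\le K^k\exp\Bigl(-\bigl(\tfrac13-\eps\bigr)\sum_i|J_i|\Bigr).$$
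\end{lemma}

\begin{proof}
Let $Q\subset\Omega$ be a conformal rectangle with two opposite {\it sides} on $\partial\Omega$. Call the other two its {\it ends}, and let $L$ be the extremal distance between them. Let $w$ be the infimum of the lengths of curves in $Q$ that join the sides. Suppose that a curve of diameter $\sigma$ joins the ends. Every curve joining the sides meets it, and so has length at least $w$ inside a fixed disc of radius $\sigma+w$. Hence
\begin{equation}\label{e.ext}
1/L\ge w^2/\bigl(\pi(\sigma+w)^2\bigr).
\end{equation}
Every curve joining the ends also meets a fixed curve of length at most $2w$. The RSW bound for crossing an annulus therefore gives, provided $w\ge1/10$,
\begin{equation}\label{e.rsw}
\P[\text{an open path in $Q$ joins the ends}]\le CL^{-c}.
\end{equation}

A {\it block} is a set $\psi(\{u<\Re\zeta<u+m\})$ with $[u,u+m]\subset[2,\ell]$. Its extremal length is $m/\pi$. If $x$ is reached, then every block has an open crossing from end to end. A curve joining the sides of a block is a crosscut that separates $0$ from the center of $x$. A crosscut of $\Omega$ of length less than $1/10$ cuts off only a small piece next to one edge or vertex, so $w\ge1/10$ for all blocks. By (\ref{e.ext}), there is then an absolute constant $m_0$ such that no hexagon meets two blocks that are $m_0$ apart in the variable $u$. Crossings of such blocks are independent. Part (a) follows from (\ref{e.rsw}) with a fixed large $m$.

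For (b), it suffices to show that for each $m\ge10$, a block of length $m$ is crossed with probability at most $Ce^{-m/3}$ once $\rho(u)$ is large enough, where $C$ is absolute. Indeed, we then choose $m$ so that $Ce^{-m/3}\le e^{-(1/3-\eps)(m+m_0)}$, and pack each $J_i$ with separated blocks.

Consider a sequence of blocks with $\rho(u)\to\infty$, and shift so that $u=0$. After translating and dividing by $\rho(u)$, the mesh tends to zero, and a subsequence of the maps $\psi$ converges locally uniformly to a univalent map. For small $\delta>0$, let
$$Q_\delta=[1,m-1]\times[-\pi/2+\delta,\ \pi/2-\delta].$$
Apply Smirnov's theorem to the images, under the limit map, of rectangles close to $Q_\delta$. It shows that, in the limit, the probability that $\psi(Q_\delta)$ has no closed crossing from top to bottom is at most $Ce^{-m/3}$.

If such a closed crossing exists, explore from the left until the leftmost one is found. In the strip, extend it to $\partial\Sigma$ by two vertical segments of length $\delta$. An open crossing of the block has to meet one of these segments. After its last visit to them, it stays to the right of the extended curve. It then crosses the half-annulus of radii $2\delta$ and $1/2$ centered at the foot of one of the segments, and it does so on unexplored hexagons. The images of these half-annuli have extremal length at least $c\log(1/\delta)$, and they have $w\ge c(m,\delta)\,\rho(u)\ge1$. By (\ref{e.rsw}), the conditional probability of such a crossing is at most $C(\log(1/\delta))^{-c}$. This is less than $e^{-m/3}$ for small $\delta$.
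\end{proof}

\section{Remaining proofs}

\noindent{\bf Proof of Theorems \ref{t.carrier} and \ref{t.trace}.}
We begin with the upper bounds. A square root followed by a M\"obius transformation maps $G$ onto a bounded domain. The inverse map is rational, so it does not increase dimension away from its pole. We may therefore assume that $G$ is bounded. It is enough to treat $Z\cap[1,2)$.

Choose $t>0$ and $q$ with $\Pi(t)<q<p$, and note that $q>0$. The definition of $\Pi$ gives
\begin{equation}\label{e.sum}
\sum_{I\subset[1,2),\ |I|=2^{-n}}d_I^t\le C\,2^{qn}.
\end{equation}
Let $0<\theta<(p-q)/t$. At most $C2^{(q+\theta t)n}$ of these intervals have $d_I>2^{-\theta n}$. By (\ref{e.hit}) and Borel--Cantelli, $Z$ meets only finitely many such intervals over all $n$. So almost surely $Z\cap[1,2)$ is contained in one of the sets
$$E_{n_0}=\{x\in[1,2):d_{I_n(x)}\le2^{-\theta n}\text{ for all }n\ge n_0\}.$$

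For small $r$, an interval with $d_I\ge r$ that meets $E_{n_0}$ has $|I|\ge r^{1/\theta}$. By (\ref{e.sum}), there are at most $Cr^{-t-q/\theta}$ such intervals. Lemma \ref{l.cover} shows that the closure of $f(E_{n_0})$ has dimension at most $t+q/\theta$. The union of these closures contains $f(Z\cap[1,2))$ almost surely. As $\theta\uparrow(p-q)/t$ and $q\downarrow\Pi(t)$, the bound tends to $pt/(p-\Pi(t))$. A countable intersection of carriers is a carrier, so there is one of dimension at most $d(\kappa)$.

By (\ref{e.hit}) and (\ref{e.sum}), the sum of $d_I^t$ over all dyadic $I\subset[1,2)$ that meet $Z$ has finite expectation. So almost surely $O(r^{-t})$ of these intervals have $d_I\ge r$. Lemma \ref{l.cover}, applied to $E=Z\cap[1,2)$, gives $\dim f(E)\le t$. Every $t>D(\kappa)$ is allowed here, which proves the upper bound in (ii).

\medskip
We turn to the lower bounds. For any conformal $f$ and almost every $x$, the limit $f(x)$ is finite and $\log|f'(x+iy)|=o(\log(1/y))$, by Makarov's law of the iterated logarithm \cite{M1}. Intersect all rational translates of the set of these $x$, and call the result $A$. Lemma \ref{l.meet} gives $\dim(Z\cap A)\ge1-p$ almost surely. Lemma \ref{l.compress} with $\theta=1$ completes the proof of (ii).

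Next, take $(s,\theta)$ from Lemma \ref{l.dual}(c) and $f$ from Lemma \ref{l.snow}. Apply Lemma \ref{l.meet} to $A=A_0+\Gamma$, and Lemma \ref{l.compress} to $Z\cap A$. Almost surely,
$$\dim f(Z)\ge(s-p)/\theta=D(\kappa).$$
The map $w\mapsto1/(w+i)$ makes the domain bounded without changing dimensions. This proves (iii).

Now let $d<d(\kappa)$. Take $(s,\theta)$ from Lemma \ref{l.dual}(d) and $f$ from Lemma \ref{l.snow}, and let $Y$ be a carrier. Almost surely, $Z$ misses the Borel set of those $x\in A_0$ at which $f(x)$ does not exist or lies outside $Y$. By Frostman's lemma and Lemma \ref{l.cap}(a), this set has dimension at most $p<s$. The rest of $A_0$ therefore has dimension at least $s$. Lemma \ref{l.compress} gives $\dim Y\ge s/\theta>d$. After the same M\"obius map, this completes the proof of Theorem \ref{t.carrier}.

\medskip
It remains to prove (i). Suppose that $\mu$ satisfies (\ref{e.energy}) with $d>0$. By restriction, scaling and symmetry, we may assume that it lives on $[1,2]$. The measure $\nu$ of Lemma \ref{l.cap}(a) is nonzero with positive probability, and its image under $f$ has finite expected $d$-energy. So $\dim f(Z)\ge d$ with positive probability.

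Conversely, suppose that $\dim f(Z\cap[1,2])>d>0$ with positive probability. On this event, Frostman's lemma gives a probability measure of finite $d$-energy on $f(Z\cap[1,2])$, which lifts to a measure $\nu$ on $Z\cap[1,2]$. The Jankov--von Neumann theorem \cite[Theorem 18.1]{K} provides the lift, and it allows us to choose $\nu$ measurably. Set $\nu=0$ off the event, and also when the energy exceeds a large constant. Then $\mu=\E\,\nu$ is not zero.

By scaling, for $w,w'\in\C$,
\begin{equation}\label{e.kernel}
|w-w'|^{-d}=c_d\int_0^\infty\!\!\int_\C\1\{|w-z|<r,\ |w'-z|<r\}\,dA(z)\,\frac{dr}{r^{d+3}}.
\end{equation}
Apply Lemma \ref{l.cap}(b) to the restriction of $\nu$ to $\{x:|f(x)-z|<r\}$, and integrate over $z$ and $r$ as in (\ref{e.kernel}). The result is
$$\iint\frac{d\mu(x)\,d\mu(y)}{|x-y|^p\,|f(x)-f(y)|^d}\le C\,\E\iint\frac{d\nu(x)\,d\nu(y)}{|f(x)-f(y)|^d}<\infty.$$
\qed

\bigskip
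\noindent{\bf Proof of Theorem \ref{t.perc}.}
Here $p=1/3$. The difficulty in the upper bound is that Cardy's formula says nothing about necks whose width is comparable to the mesh. We therefore cut each geodesic according to Euclidean scale, and use only an initial part of each piece.

Fix $t>0$ and $q$ with $\Pi(t)<q<1/3$. Take $\eps>0$ so small that $\sqrt\eps<q/4$ and $q<1/3-\eps$. Put
$$b=n^\eps,\qquad R_k=nb^{-k},\qquad T=(\log n)^2,\qquad\Lambda=(2/q)\log b.$$
Let $k_0$ be the largest $k$ with $R_k\ge n^{\sqrt\eps}$. By Lemma \ref{l.cross}(a), the expected number of reached hexagons with $\ell(x)>T$ is $o(1/n)$. We discard all $x$ with $\ell(x)>T$.

For a remaining $x$ and $0\le k\le k_0$, let $u_k$ be the last time in $[0,\ell(x)]$ at which $\rho\ge R_k$. Then $\rho(u_k)=R_k$. By (\ref{e.rho}), the geodesic stays within distance $2TR_k$ of $\psi(u_k)$ after time $u_k$. Set
$$\ell_k=\min(u_{k+1}-u_k,\Lambda),\qquad H(x)=\sum_{k<k_0}\ell_k.$$
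On $[u_k,u_k+\ell_k]$ we have $\rho\ge c\,n^{\sqrt\eps-4\eps/q}$, which tends to infinity. As $k_0\le1/\eps$, Lemma \ref{l.cross}(b) gives
\begin{equation}\label{e.one}
\P[x\text{ is reached}]\le Ce^{-(1/3-\eps)H(x)}.
\end{equation}
We claim that for large $n$, uniformly in $\Omega$,
\begin{equation}\label{e.count}
\sum_xe^{-qH(x)}\le n^{t+3\sqrt\eps}.
\end{equation}

Fix a maximal $1$-separated set in the hyperbolic metric of $\Omega$, and let $w_k$ be a point of it within hyperbolic distance $1$ of $\psi(u_k)$. Then $\dist(w_k,\partial\Omega)$ is comparable to $R_k$. Given $w_k$, assign to each possible successor $w_{k+1}$ the largest value of $e^{-q\ell_k}$ among the hexagons $x$ that produce this pair. We estimate the total weight of the successors. By area, there are at most $CT^2b^2$ of them. So those whose weight comes from $\ell_k=\Lambda$ contribute at most $CT^2$.

For the others, let $U$ be the component of $\Omega\cap\{|z-w_k|<4TR_k\}$ containing $w_k$. It is simply connected. Every point of the geodesic after time $u_k$ is within distance $R_k$ of $\partial\Omega$, and at distance at least $TR_k$ from the circle. Its hyperbolic distance in $\Omega$ to $\Omega\setminus U$ is therefore at least $c\log T$. By the Schwarz lemma, the hyperbolic metrics of $U$ and $\Omega$ have ratio $1+o(1)$ at such points. Hence the hyperbolic distance in $U$ from $w_k$ to $w_{k+1}$ is at most $(1+o(1))\ell_k+O(1)$.

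Choose $q'$ with $\Pi(t)<q'<q$. Apply Lemma \ref{l.dual}(b) to the Riemann map of $(U-w_k)/(4TR_k)$. The successors are $1$-separated in $U$, and after this rescaling their distance to the boundary is comparable to $1/(Tb)$. So at most $C(Tb)^te^{q'j}$ of them lie at hyperbolic distance between $j$ and $j+1$ from $w_k$ in $U$. Their total weight is at most
$$C(Tb)^t\sum_{j\ge0}e^{q'j}\,e^{-(q-o(1))j}\le C(Tb)^t.$$
There are $O(1)$ choices for $w_0$. Given $w_{k_0}$, there are at most $C(TR_{k_0})^2$ choices for $x$. The sum in (\ref{e.count}) is thus at most
$$C\,(CT^{t+2}b^t)^{k_0}(TR_{k_0})^2\le n^{t+2\sqrt\eps+2\eps+o(1)},$$
which proves the claim.

Now (\ref{e.one}) and (\ref{e.count}) give $\E\,\cN(\Omega)\le Cn^{t+3\sqrt\eps}$. Let $\eps\to0$ and $t\downarrow D(6)$ to obtain the upper bound in the first assertion.

For the second assertion, take $\alpha>(t+3\sqrt\eps)/(1/3-\eps-q)$. By (\ref{e.count}), at most $n^{t+3\sqrt\eps+q\alpha}$ hexagons have $H(x)\le\alpha\log n$. The probability that some other hexagon is reached is at most
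$$C\,n^{t+3\sqrt\eps-(1/3-\eps-q)\alpha}+o(1/n),$$
which decays like a power of $n$. The exponent $t+3\sqrt\eps+q\alpha$ can be made arbitrarily close to $pt/(p-\Pi(t))$, and hence to $d(6)$.

\medskip
For the lower bound, take $(s,\theta)$ from Lemma \ref{l.dual}(c) and $f$ from Lemma \ref{l.snow}. Replace $f(z)$ by $f(200z)/200$, and define $F$ by (\ref{e.F}). Then $\{|z|<0.9\}\subset F(\D)\subset\D$. Let $G_n=2nF(\D)$, and let $\Omega$ be the component containing $0$ of the interior of the union of the hexagons contained in $G_n$. For large $n$ we have $\Omega\in\cD_n$.

Fix $\eps>0$, and let $\ell$ be within $O(1)$ of $(1-\eps)\theta^{-1}\log n$. By (\ref{e.snow}), there are $e^{(s-o(1))\ell}$ geodesics of $G_n$ of length $\ell$ that start at $0$, have $1$-separated endpoints, and stay at distance at least $n^{\eps/2}$ from $\partial G_n$.

Take one of them, and use strip coordinates for $G_n$ as in Section 4. Fix a small $\delta$ and a large $m$, and take $\ell$ to be a multiple of $m$. Let $V=[-\pi/2+\delta,\pi/2-\delta]$. Require open horizontal crossings of the rectangles $[jm-1,(j+1)m+1]\times V$ for $0\le j<\ell/m$. Require also open vertical crossings of $[jm-1,jm+1]\times V$ for $0\le j\le\ell/m$. For large $n$, the images of all these rectangles lie in $\Omega$ and are large compared with the mesh.

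By Smirnov's theorem and the compactness of univalent maps, each horizontal crossing has probability at least $c\exp(-\pi m/(3|V|))$, and each vertical one has probability at least $c$. Here $c$ is absolute. By FKG, they all occur with probability at least $e^{-(1/3+\eps)\ell}$, if $\delta$ and $m$ are suitably chosen.

Let $z$ be the endpoint of the geodesic and $\rho=\dist(z,\partial G_n)$. By RSW and FKG, at the cost of a constant factor we can join the first crossing to $\{|w|<n/2\}$ inside $\Omega$. At a similar cost we can join the last crossing to an open circuit in $\{2\rho<|w-z|<3\rho\}$, by a path within distance $C\rho$ of $z$. This circuit meets the complement of $\Omega$. So some boundary hexagon within distance $C\rho$ of $z$ is reached.

A given hexagon is counted in this way for only $O(\log n)$ endpoints, namely boundedly many for each dyadic size of $\rho$. Therefore
$$\E\,\cN(\Omega)\ge n^{(1-\eps)(s-1/3-\eps)/\theta-o(1)}.$$
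Let $\eps\to0$, and recall that $(s-1/3)/\theta=D(6)$.
\qed

\bigskip
\noindent{\bf Proof of Proposition \ref{p.numbers}.}
The bound $B(t)<t^2/4$ of \cite{BIPS} says that $\Pi(t)<(1-t/2)^2$ for $0<t<2$. Taking $t=2-2\sqrt p$ gives the estimate for $D(\kappa)$. Taking $t=2\sqrt{1-p}$ in (\ref{e.def}) gives $d(\kappa)<1+\sqrt{1-p}$.

We have $\Pi(1)>0.23$ by \cite{BS}, and $\Pi(1.28)<0.1296$. By convexity,
$$\Pi(0.71)\ge\Pi(1)+\tfrac{29}{28}\bigl(\Pi(1)-\Pi(1.28)\bigr)>\tfrac13,$$
so $D(6)>0.71$.

It is known that $B(t)\ge ct^2$ for small $t$ \cite[Chapter 8]{P}. By convexity this holds on $[0,2]$ with a smaller $c$, and only $t\le2$ matters in (\ref{e.def}). With $\eps=1-p$, we get
$$p-\Pi(t)\le t-\eps-ct^2\le t\,(1-2\sqrt{c\eps}).$$
Hence $d(\kappa)\ge(1-\eps)/(1-2\sqrt{c\eps})\ge1+c'\sqrt\eps$ for small $\eps$.

Finally, $D(\kappa)<1$ if and only if $B(1)<p$. Now use Theorem \ref{t.trace}(ii) and (iii), together with $0.23<B(1)<1/4$.
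\qed

\section{Related results}

Two independent $\SLE_\kappa$ curves in the upper and lower half planes can meet on the line when $\kappa>16/3$. In \cite{GRS} it is shown that for each $\kappa<8$ there is a Jordan curve across which they never meet. Lemma \ref{l.cap} gives an exact criterion, and it shows that no Jordan curve lowers the threshold $16/3$.

Let $f_1$ and $f_2$ map $\H$ conformally onto the two sides of a Jordan curve in the sphere. Let $h=f_2^{-1}\circ f_1$ be the welding homeomorphism of the extended real line. Take independent traces $\gamma_1,\gamma_2$ with parameters $\kappa_1,\kappa_2\in(4,8)$, and define $Z_j$ and $p_j$ as before.

\begin{prop}
The sets $f_1(Z_1)$ and $f_2(Z_2)$ intersect with positive probability if and only if there is a probability measure $\mu$, supported on a compact interval on which $x$ and $h(x)$ are finite and nonzero, such that
\begin{equation}\label{e.two}
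\iint\frac{d\mu(x)\,d\mu(y)}{|x-y|^{p_1}\,|h(x)-h(y)|^{p_2}}<\infty.
\end{equation}
If $1/\kappa_1+1/\kappa_2\ge3/8$, they are almost surely disjoint for every Jordan curve.
\end{prop}

\begin{proof}
Lemma \ref{l.cap} holds on any compact interval not containing $0$, with a constant depending on the interval. Suppose that (\ref{e.two}) holds. Part (a) of the lemma gives a measure $\nu$ on $Z_1$, nonzero with positive probability, whose image under $h$ has finite $p_2$-energy. Conditionally on such a $\nu$, the set $Z_2$ meets $h(Z_1)$ with positive probability, again by (a).

Conversely, suppose that $Z_1\cap h^{-1}(Z_2)$ meets an interval as in the statement with positive probability. Let $\nu$ be the unit mass at the leftmost such point, and $\nu=0$ if there is none. The measure $\nu'=\E[\nu\mid\gamma_2]$ is carried by $h^{-1}(Z_2)$. Part (b), applied to $\gamma_1$ conditionally on $\gamma_2$, gives $I_{p_1}(\nu')\le C$. Now apply (b) to $\gamma_2$ and to the image under $h$ of the restriction of $\nu'$ to $(z-r,z+r)$. Integrating against $r^{-p_1-2}\,dz\,dr$, as in (\ref{e.kernel}), shows that the nonzero measure $\E\,\nu'$ satisfies (\ref{e.two}).

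The last hypothesis says that $p_1+p_2\ge1$. On the interval in question, $h$ is monotone. Choose the sign so that $u(x)=x\pm h(x)$ satisfies
$$|u(x)-u(y)|=|x-y|+|h(x)-h(y)|.$$
The kernel in (\ref{e.two}) is then at least $c/|u(x)-u(y)|$. No probability measure on the line has finite $1$-energy, so (\ref{e.two}) fails.
\end{proof}

The threshold case $\kappa_1=\kappa_2=16/3$, which corresponds to the FK Ising model, is included.

\end{document}
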